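# The exact entanglement threshold for random induced states

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random state on $\mathbb C^d\otimes\mathbb C^d$ induced by an environment of dimension $s$ is a normalized complex Wishart matrix. Aubrun, Szarek and Ye showed that it changes from entangled to separable at a threshold between $cd^3$ and $Cd^3\log^2d$. We prove that the threshold is $(\kappa+o(1))d^3$, with an explicit constant $\kappa\approx0.07767$. We also find the exact threshold for any fixed number of parties, and the exact asymptotics of the volume radius of the set of separable states. The main step is a cumulant estimate. It implies that the spherical mean widths of this set and of its polar are asymptotically reciprocal.

## 1. Introduction

Fix $r\ge2$, put $D=d^r$ and $p=2r$, and let $d\to\infty$. Constants $c,C$ may depend on $r$. Let $\Sigma$ be the product of $r$ unit spheres of $\mathbb C^d$, with uniform probability measure $dx$. For $x\in\Sigma$ put
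$$P(x)=x_1x_1^*\otimes\cdots\otimes x_rx_r^* .$$
The set of (fully) *separable* states is $\mathcal S=\operatorname{conv}P(\Sigma)$. All other states are *entangled*.

A *random induced state* $\rho$ is the partial trace over $\mathbb C^s$ of a uniformly random pure state on $\mathbb C^D\otimes\mathbb C^s$. Equivalently, $\rho=W/\operatorname{tr}W$, where $W=AA^*$ and $A$ is a $D\times s$ matrix of independent standard complex Gaussians. We ask for which $s$ the state $\rho$ is separable.

### Previous results

For $r=2$, Hayden, Leung and Winter [HLW] proved typical separability when $s$ is of order $d^4$. The best result I know is due to Aubrun, Szarek and Ye [ASY]. They proved that there is a sharp threshold $s_0$, and that
$$c\,d^{2r-1}\le s_0\le C\,d^{2r-1}\log^2d .$$
The logarithm comes from the $MM^*$ estimate of convex geometry. For general convex bodies that estimate must lose a logarithm. Thus the order of $s_0$ was left open.

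The related problem of the volume of $\mathcal S$ was raised in [ZHSL]. Aubrun and Szarek [AS] found its volume radius up to constant factors.

### New results

Let $a_*$ be the unique solution in $(0,1)$ of
$$a+\log(1-a)+\frac{a^2}{p(1-a)}=0, \tag{1}$$
and define
$$\gamma_r=\frac{p-(p-1)a_*}{\sqrt{1-a_*}},\qquad s_*=\frac{d^{2r-1}}{\gamma_r^2}. \tag{2}$$
For $r=2$ we have $a_*\approx0.80452$, $\gamma_2\approx3.5882$ and $s_*\approx0.07767\,d^3$.

For Hermitian matrices write $B\cdot B'=\operatorname{tr}BB'$ and
$$M(B)=\max_{x\in\Sigma}B\cdot P(x).$$
Every separable state satisfies $\operatorname{tr}\rho^2\le M(\rho)$.

**Theorem 1.** Fix $r\ge2$ and $\varepsilon>0$, and let $s=s(d)$.

1. If $s\ge(1+\varepsilon)s_*$, then $\rho$ is separable with probability tending to $1$.
2. If $s\le(1-\varepsilon)s_*$, then with probability tending to $1$ we have $\operatorname{tr}\rho^2>M(\rho)$, so $\rho$ is entangled.

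This removes the logarithm and identifies the constant. It also shows that the witness $M(\rho)I-\rho$ detects entanglement all the way up to the threshold.

Let $V$ be the space of traceless Hermitian $D\times D$ matrices and let $K=\mathcal S-I/D\subset V$. Write $\|B\|_K=\inf\{t>0:B\in tK\}$. This gauge is convex and positively homogeneous, but not symmetric. On $V$, the function $M$ is the support function of $K$. Let $G$ be a standard Gaussian vector in $V$, and put $w=\mathbb E M(G)$. Theorem 1 follows from the next two results.

**Theorem 2.** $\ \mathbb E\|G\|_K\cdot\mathbb E M(G)=(1+o(1))\dim V$.

**Theorem 3.** $\ w=(\gamma_r+o(1))\sqrt d$.

Theorem 2 says that $K$ satisfies the $MM^*$ estimate with constant $1+o(1)$, as a Euclidean ball does.

For $r=2$, the threshold of [ASY] is by definition $s_0=(\mathbb E\|G\|_K/D)^2$. Hence $s_0\sim s_*$. By [ASY, Theorem 2.3], the failure probabilities in Theorem 1 are then at most $2e^{-c(\varepsilon)d^3}$ for large $d$.

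The volume radius $\operatorname{vrad}$ of a body is the radius of the Euclidean ball with the same volume. We use the Hilbert–Schmidt metric.

**Corollary 4.** We have $\operatorname{vrad}(\mathcal S)\sim\gamma_r d^{1/2-r}$. If $\mathcal D$ is the set of all states, then
$$\left(\frac{\operatorname{vol}\mathcal S}{\operatorname{vol}\mathcal D}\right)^{1/(D^2-1)}\sim\frac{e^{1/4}\gamma_r}{d^{(r-1)/2}}.$$
For $r=2$ the right side is approximately $4.607/\sqrt d$.

### Method and credits

Our cumulant estimate resembles Bryc's proof of asymptotic normality for traces of polynomials in Wishart matrices [Br]. He expands a log-partition function in cumulants. Wishart moment formulas then show that each further order costs a power of the dimension, so that nothing beyond the second cumulant survives.

We consider a Gibbs measure on product states whose Hamiltonian is a Gaussian matrix. Its barycenter is always separable. The Hermite coefficients of the barycenter are averaged cumulants, and the one of order $l$ carries a factor $D^{-l/2}$ at every temperature (Lemma 5). After a slight smoothing, the barycenter is therefore a multiple of the Hamiltonian, up to a negligible error. This gives Theorem 2.

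The use of the first Gaussian chaos in $MM^*$ estimates goes back to Figiel, Tomczak-Jaegermann and Pisier; see [Pi]. Hermite expansions of free energies appear in [Cha].

Theorem 3 computes the ground state of a complex spherical spin glass. The number $\gamma_r/\sqrt p$ equals the ground state energy of the real spherical $p$-spin model [ABC]. Related results are known for injective norms and for balanced real models [DM, BS], but our covariance $\prod_j|x_j^*x_j'|^2$ is not among those treated there. Chen [Che] recently gave a general variational formula for spherical vector spin glasses, which we do not use. We prove the upper bound by the Kac–Rice method of [ABC, DM]. The lower bound uses a planted model, and is motivated by the coincidence of thresholds in tensor PCA [JLM].

## 2. Preliminaries

We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm of a vector, matrix or tensor. Besides standard Gaussian concentration and the Gaussian Poincaré inequality, we use the following results.

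**(F1)** [GB] If $B$ is Hermitian on a $k$-partite system, $k\ge2$, and $|B|\le2^{1-k/2}$, then $I+B$ is a positive multiple of a separable state.

**(F2)** [ASY, Proposition 3.1] If $D\to\infty$ and $s/D\to\infty$, then
$$\mathbb E\|\rho-I/D\|_{K'}=(1+o(1))\frac{\mathbb E\|G\|_{K'}}{D\sqrt s},$$
uniformly over convex bodies $K'\subset V$ with $0$ in their interior.

**(F3)** [Tr, Theorem 4.1.1] For real symmetric $n\times n$ matrices $T_i$ and independent standard Gaussians $g_i$,
$$\mathbb E\Big\|\sum g_iT_i\Big\|_{op}\le\sqrt{2\log(2n)}\,\Big\|\sum T_i^2\Big\|_{op}^{1/2}.$$

**Symmetry.** The group $\mathcal U=U(d)^r$ acts on $V$ by conjugation. For nonempty $J\subset\{1,\dots,r\}$, let $V_J$ be spanned by the tensor products whose factors are traceless Hermitian for $j\in J$ and equal to $I$ for $j\notin J$. Then $V=\bigoplus_JV_J$ is an orthogonal decomposition into absolutely irreducible, pairwise inequivalent representations.

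Let $V'=V_{\{1,\dots,r\}}$, let $V''$ be its orthogonal complement in $V$, and let $\Pi$ be the projection onto $V'$. Then
$$n:=\dim V'=(d^2-1)^r\sim D^2,\qquad \dim V''\le rD^2/d^2.$$
By (F1),
$$\|B\|_K\le CD|B|\quad(B\in V),\qquad \|B\|_K\le CDd^{-1/2}|B|\quad(B\in V''). \tag{3}$$
For the second bound, write each component $B_J$ as $B'\otimes I$, where $|B'|\le d^{-1/2}|B_J|$. Then apply (F1) to the factors in $J$, or use positivity if $|J|=1$.

**Nets.** Call $x,x'\in\Sigma$ *close* if $|x_j-x_j'|\le1/D$ for all $j$. In that case $|P(x)-P(x')|\le2r/D$. By the usual volume bound, there is a net of at most $(3D)^{pd}$ points such that every point is close to a net point. By homogeneity, the points close to any given point have measure at least $(3D)^{-pd}$.

**The constant.** The function
$$a\mapsto\frac{-a-\log(1-a)}{a^p}=\sum_{k\ge2}\frac{a^{k-p}}k$$
is strictly convex in $\log a$ and tends to infinity at both ends of $(0,1)$. Its critical point equation is (1). Hence $a_*$ is well defined and is the unique minimizer. Let $t_*$ be the minimum value. Then
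$$f(a):=t_*a^p+a+\log(1-a)\le0\quad\text{on }[0,1), \tag{4}$$
with equality exactly at $0$ and $a_*$. The conditions $f'(a_*)=0$ and $f''(a_*)\le0$ give
$$pt_*a_*^{p-2}(1-a_*)=1,\qquad(p-1)(1-a_*)\le1. \tag{5}$$

## 3. Proof of Theorem 2

In this section we use $c\sqrt d\le w\le C\sqrt d$. This follows from Theorem 3, whose proof in Sections 4 and 5 is independent.

Since $|G|^2\le\|G\|_KM(G)$, Cauchy–Schwarz gives
$$w\,\mathbb E\|G\|_K\ge(\mathbb E|G|)^2\sim D^2.$$
It remains to prove the reverse inequality.

### 3.1 The cumulant estimate

Put $X(x)=P(x)-I/D$. For $\beta>0$ and $B\in V$ define
$$F(B)=\frac1\beta\log\int e^{\beta B\cdot X(x)}\,dx .$$
Let $\langle\cdot\rangle_B$ be the corresponding Gibbs average, extended to independent samples $X^1,X^2,\dots$. The function $F$ is convex, $F(0)=0$, and
$$\nabla F(B)=\langle X\rangle_B\in K .$$

**Lemma 5.** Let $B$ be a random element of $V$ whose law is $\mathcal U$-invariant. For all $l\ge1$ and $\beta>0$,
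$$|\mathbb E\nabla^lF(B)|\le2\,\beta^{l-1}\,l^{rl}\,D^{-l/2}.$$

*Proof.* Let $g$ be a standard complex Gaussian vector in $\mathbb C^d$. The Wishart moment formula ([GLM]; [Br, Theorem 2.1] with shape parameter $1$) reads
$$\mathbb E(g^*Hg)^l=\sum_{\pi\in S_l}\ \prod_{c\text{ cycle of }\pi}\operatorname{tr}H^{|c|}.$$
This equals $l!$ when $H$ is a rank-one projection, and it is at least $d^l$ when $H=I$. Since $|g|$ and $g/|g|$ are independent, it follows that for every $x'\in\Sigma$,
$$\int(P(x')\cdot P(x))^l\,dx\le(l!)^rD^{-l}.$$
Now $X(x')\cdot X(x)=P(x')\cdot P(x)-1/D$ is a difference of two nonnegative numbers. Therefore
$$\int|X(x')\cdot X(x)|^l\,dx\le2(l!)^rD^{-l}.$$

Take arbitrary $X_1,\dots,X_l\in X(\Sigma)$, not necessarily distinct, and let $U$ be Haar distributed in $\mathcal U$. Write $UX_i$ for its action. Each $UX_i$ is uniform on $X(\Sigma)$. Hölder's inequality gives
$$\Big|\mathbb E_U\bigotimes_{i=1}^lUX_i\Big|^2=\mathbb E_U\prod_{i=1}^l(X_i\cdot UX_i)\le2(l!)^rD^{-l}. \tag{6}$$

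The tensor $\beta^{1-l}\nabla^lF(B)$ is the $l$-th cumulant of $X$ under the Gibbs measure. By the moment–cumulant formula it equals
$$\sum_{\mathcal V}(-1)^{|\mathcal V|-1}(|\mathcal V|-1)!\ \big\langle X^{\mathcal V(1)}\otimes\cdots\otimes X^{\mathcal V(l)}\big\rangle_B .$$
Here $\mathcal V$ runs over the set partitions of $\{1,\dots,l\}$, and $\mathcal V(i)$ is the index of the block containing $i$.

After averaging over $B$, the joint law of the samples is invariant under the simultaneous action of $\mathcal U$. We may therefore insert $\mathbb E_U$ into each term and apply (6). Finally, $\sum_{\mathcal V}(|\mathcal V|-1)!\le l^l$, and $l^l(l!)^{r/2}\le l^{rl}$ because $r\ge2$. ∎

### 3.2 Hermite expansion of the barycenter

Set $\beta=d^{3/5}$. Let $\Gamma=\Pi G$, a standard Gaussian vector in $V'$. Let $m:V'\to K$ be the restriction of $\nabla F$ to $V'$, and write its Hermite expansion as $m(\Gamma)=\sum_{k\ge0}m_k(\Gamma)$.

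Gaussian integration by parts gives $\mathbb E|m_k|^2=|\mathbb E\nabla^km(\Gamma)|^2/k!$. The tensor $\nabla^km$ is an orthogonal projection of $\nabla^{k+1}F$. So Lemma 5 yields
$$\|m_k\|_{L^2}\le2\beta^k(k+1)^{r(k+1)}D^{-(k+1)/2}. \tag{7}$$

Since $V$ has no nonzero invariant vector, $m_0=0$. The linear map $m_1:V'\to V$ is equivariant. By Schur's lemma, $m_1(\Gamma)=\alpha\Gamma$ for some real $\alpha$.

Fix $\theta\in(0,1)$ and let $\Gamma'$ be an independent copy of $\Gamma$. By Mehler's formula and the convexity of $K$,
$$\theta\alpha\Gamma+\theta^2m_2(\Gamma)+\sum_{k\ge3}\theta^km_k(\Gamma)=\mathbb E_{\Gamma'}\,m\big(\theta\Gamma+\sqrt{1-\theta^2}\,\Gamma'\big)\in K \tag{8}$$
almost surely. We estimate the three terms on the left. Put $\ell=\mathbb E\|\Gamma\|_K$.

**The linear term.** By convexity and $F(0)=0$,
$$\alpha n=\mathbb E\,\Gamma\cdot\nabla F(\Gamma)\ge\mathbb EF(\Gamma).$$
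Restrict the integral defining $F$ to the points close to a maximizer. This gives
$$F(\Gamma)\ge M(\Gamma)-\frac{2r|\Gamma|}D-\frac{pd\log(3D)}\beta,$$
and so $\mathbb EF(\Gamma)\ge\mathbb EM(\Gamma)-o(\sqrt d)$.

Next, $\Pi X(x)=\bigotimes_j(x_jx_j^*-I/d)$. Hence $(G-\Gamma)\cdot X(x)$ has variance at most $1-(1-1/d)^r\le r/d$. A union bound over the net gives $\mathbb EM(G-\Gamma)=O(\sqrt{\log d})$. Since $M$ is subadditive, we conclude that
$$\alpha\ge(1-o(1))\,w/D^2. \tag{9}$$

**The terms of degree at least three.** Let $L=\lceil\log^2d\rceil$. Then $\beta(L+1)^rD^{-1/2}\to0$. Use (7) for $3\le k\le L$. For $k>L$, use orthogonality and $|m|\le1$. With (3) we obtain
$$\mathbb E\Big\|-\sum_{k\ge3}\theta^km_k\Big\|_K\le CD\Big(\frac{\beta^3(L+1)^{4r}}{D^2}+\theta^L\Big)=o(1), \tag{10}$$
because $\beta^3=d^{9/5}$ and $D\ge d^2$.

**The quadratic term.** For its component in $V''$, the second bound in (3) and (7) give
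$$\mathbb E\|-(m_2-\Pi m_2)\|_K\le C\beta^2(dD)^{-1/2}=o(1). \tag{11}$$

For its component in $V'$, choose orthonormal coordinates on $V'$ and put $T_{ijk}=\mathbb E\,\partial_i\partial_j\partial_kF(\Gamma)$. This tensor is symmetric and $\mathcal U$-invariant. By Lemma 5, $|T|\le C\beta^2D^{-3/2}$. Define
$$T_i=(T_{ijk})_{j,k},\qquad T(\Gamma)=\sum_i\Gamma_iT_i,\qquad Q(\Gamma)=T(\Gamma)\Gamma .$$
Then $\Pi m_2=\frac12(Q(\Gamma)-\mathbb EQ(\Gamma))$.

By symmetry of $T$, we have $Q(\Gamma')-Q(\Gamma)=T(\Gamma'+\Gamma)(\Gamma'-\Gamma)$. This has the same law as $2T(\Gamma)\Gamma'$. Jensen's inequality gives
$$\mathbb E\|-\Pi m_2\|_K\le\mathbb E\|T(\Gamma)\Gamma'\|_K\le\ell\ \mathbb E\|T(\Gamma)\|_{op}.$$
The last step uses $\mathbb E\|S\Gamma'\|_K\le\ell$ for every linear contraction $S$ of $V'$. This is again Jensen's inequality, since $S\Gamma'+(I-SS^T)^{1/2}\Gamma$ is standard Gaussian for fixed $S$.

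The operator $\sum_iT_i^2$ commutes with $\mathcal U$ and has trace $|T|^2$. By Schur's lemma it equals $(|T|^2/n)I$. So (F3) gives
$$\mathbb E\|T(\Gamma)\|_{op}\le C\beta^2D^{-5/2}\sqrt{\log d}.$$
By (9), this is at most $C\alpha d^{-3/10}\sqrt{\log d}$. Therefore
$$\mathbb E\|-\Pi m_2\|_K=o(\alpha\ell). \tag{12}$$

**Conclusion.** Solve (8) for $\theta\alpha\Gamma$, and take gauges and expectations. By (10)–(12),
$$\theta\alpha\ell\le1+o(1)+o(\alpha\ell).$$
Since $\theta<1$ is arbitrary, $\limsup\alpha\ell\le1$. By (9), $\ell\le(1+o(1))D^2/w$. Finally, (3) gives
$$\mathbb E\|G-\Gamma\|_K\le CD\sqrt{\dim V''}\le CD^2/d=o(D^2/w).$$
Thus $\mathbb E\|G\|_K\le(1+o(1))D^2/w$. ∎

## 4. The upper bound in Theorem 3

Let $Z$ be a standard Gaussian vector in the space of all Hermitian $D\times D$ matrices, so that $\mathbb E|Z_{ij}|^2=1$. Then $w=\mathbb EM(Z)$. We count the critical points of $H(x)=Z\cdot P(x)$ on $(\mathbb{CP}^{d-1})^r$. This manifold has real dimension $\nu=p(d-1)$ and volume $\pi^{\nu/2}/((d-1)!)^r$.

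**Local expansion.** Use the chart $x_j=(e_1+\xi_j)/\sqrt{1+|\xi_j|^2}$ with $\xi_j\perp e_1$, which is isometric at $0$. Write $\bigotimes_j(e_1+\xi_j)=v_0+v_1+v_2+\cdots$, where $v_k$ has degree $k$ in $\xi$. With $u=v_0^*Zv_0$,
$$H=u+2\operatorname{Re}v_0^*Zv_1+\big(v_1^*Zv_1+2\operatorname{Re}v_0^*Zv_2\big)-u|\xi|^2+O(|\xi|^3).$$
Let $B$ be the real symmetric $\nu\times\nu$ matrix of the quadratic form in parentheses.

The value $u$, the gradient and $B$ involve disjoint sets of entries of $Z$, so they are independent. The value is $N(0,1)$, the gradient is $N(0,2I_\nu)$, and the Hessian is $2(B-uI)$. Let $\mathcal N(u_0)$ be the number of critical points with value at least $u_0$. The Kac–Rice formula [AW, Chapter 6] and homogeneity give
$$\mathbb E\mathcal N(u_0)=\frac{1}{((d-1)!)^r}\ \mathbb E\big[\,|\det(B-uI)|\,1_{u\ge u_0}\big]. \tag{13}$$

**The spectrum of $B$.** View $B$ as an array of $2\times2$ blocks $B_{ij}$, indexed by the $r(d-1)$ complex coordinates. The blocks with $i\le j$ are independent centered Gaussians.

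The form $v_1^*Zv_1$ contributes $I_2$ to $\mathbb EB_{ij}B_{ji}$ for all $i,j$. The form $2\operatorname{Re}v_0^*Zv_2$ contributes another $I_2$ when $i$ and $j$ belong to different tensor factors. Hence, for every $i$,
$$\sum_j\mathbb EB_{ij}B_{ji}=\sigma^2I_2,\qquad\sigma^2:=(p-1)(d-1).$$

As in Wigner's theorem, only closed walks that traverse each edge of a tree twice contribute to the limit of $\nu^{-1}\mathbb E\operatorname{tr}(B/\sigma)^k$. Removing leaves one at a time and using the last identity shows that each rooted plane tree contributes $1+o(1)$. So the mean spectral measure of $B/\sigma$ converges in moments to the semicircle law $\mu_{sc}$ on $[-2,2]$. It therefore also converges in the Wasserstein distance $W_1$.

**The determinant.** Put $\Omega(y)=\int\log|\lambda-y|\,d\mu_{sc}(\lambda)$ and $\psi_\delta(\lambda)=\frac12\log(\lambda^2+\delta^2)$. The function $\operatorname{tr}\psi_\delta(B/\sigma-yI)$ is $(C/\delta)$-Lipschitz in $Z$. By Gaussian concentration,
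$$\mathbb E|\det(B/\sigma-yI)|\le\exp\big(\mathbb E\operatorname{tr}\psi_\delta(B/\sigma-yI)+C/\delta^2\big).$$
The semicircle density is bounded, so $\int\psi_\delta(\lambda-y)\,d\mu_{sc}(\lambda)\le\Omega(y)+C\delta$. Let $d\to\infty$ and then $\delta\to0$. We obtain
$$\mathbb E|\det(B/\sigma-yI)|\le e^{\nu\Omega(y)+o(d)}$$
uniformly in $y$. By (13) and Stirling's formula,
$$\mathbb E\mathcal N(\sigma y_0)\le e^{o(d)}\int_{y_0}^\infty e^{\nu\Theta(y)}\,dy,\qquad\Theta(y)=\frac{1+\log(p-1)}2+\Omega(y)-\frac{p-1}{2p}y^2 .$$

**The zero of $\Theta$.** For $y=z+1/z$ with $z\ge1$, we have $\Omega(y)=\log z+1/(2z^2)$ and $\Omega'(y)=1/z$. Since $p\ge4$, it follows that $\Theta'\le-1/2$ on $[2,\infty)$.

Put $b=1-a_*$ and $z=((p-1)b)^{-1/2}$. By (5), $z\ge1$. By (2), $y_*:=z+1/z=\gamma_r/\sqrt{p-1}$. Using (1),
$$2\Theta(y_*)=1-\log b+(p-1)b-\frac{(1+(p-1)b)^2}{pb}=-\Big(a_*+\log b+\frac{a_*^2}{pb}\Big)=0 .$$

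A maximizer of $H$ is a critical point. Hence $\mathbb P(M(Z)\ge\sigma(y_*+\varepsilon))\to0$ for every $\varepsilon>0$. Since $M$ is $1$-Lipschitz, $\operatorname{Var}M(Z)\le1$. As $\sigma y_*=\gamma_r\sqrt{d-1}$, we conclude that $\limsup w/\sqrt d\le\gamma_r$. ∎

## 5. The lower bound in Theorem 3

We add to $Z$ a random product state, with the largest strength at which the relative entropy stays $o(d)$. This raises $\mathbb EM$ by at most $o(\sqrt d)$. In the planted model, posterior means then supply a product vector of high energy.

### 5.1 The planted model

Put $N=pd$ and regard $\Sigma$ as a subset of $\mathbb R^N$. Let $x^0$ be uniform on $\Sigma$ and let $g$ be standard Gaussian in $\mathbb R^N$, with $x^0,g,Z$ independent. For $t,h\ge0$ we observe
$$Y=\sqrt{Nt}\,P(x^0)+Z,\qquad y=\sqrt{2dh}\,x^0+g .$$
The likelihood ratio with respect to pure noise is
$$\mathcal L=\int\exp\Big(\sqrt{Nt}\,Y\cdot P(x)+\sqrt{2dh}\,y\cdot x-\frac{N(t+h)}2\Big)dx .$$
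Put $\varphi(t,h)=N^{-1}\mathbb E\log\mathcal L$.

In this section $\langle\cdot\rangle$ denotes the posterior average, and $x^1,x^2,\dots$ are independent posterior samples. By Bayes' rule, $x^0,x^1,x^2,\dots$ are exchangeable under $\mathbb E\langle\cdot\rangle$. Define
$$\bar x_j=\langle x_j\rangle,\qquad R_j^{k,l}=(x_j^k)^*x_j^l\in\mathbb C,\qquad q=\mathbb E|\bar x_j|^2,\qquad\Delta=\mathbb E\langle|R_j^{1,2}-q|\rangle .$$
The functions $q(t,h)$ and $\Delta(t,h)$ do not depend on $j$, by symmetry.

Gaussian integration by parts gives the standard identities for Gaussian channels:
$$\partial_t\varphi=\frac12\mathbb E\Big\langle\prod_j|R_j^{1,2}|^2\Big\rangle=\frac{q^p}2+O(\Delta),\qquad\partial_h\varphi=\frac q2,\qquad r\,\partial_hq=2d\,\mathbb E|\operatorname{Cov}(x)|^2. \tag{14}$$
Here $\operatorname{Cov}$ is the real posterior covariance matrix. In particular, $q$ is nondecreasing in $h$, and $\varphi$ is convex and $\frac12$-Lipschitz in $h$.

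**Lemma 6.** For every fixed $h_0$, we have $\sup_{t\le h_0}\int_0^{h_0}\Delta(t,h)\,dh\to0$.

*Proof.* Constants in this proof may depend on $h_0$.

*Posterior fluctuations.* Let $S=\operatorname{Cov}(x_1)$, so that $|S|\le\operatorname{tr}S\le1$. By (14) and symmetry, $\mathbb E|S|^2\le\partial_hq/(2d)$. With $\zeta^k=x_1^k-\bar x_1$,
$$R_1^{1,2}-|\bar x_1|^2=\bar x_1^*\zeta^2+(\zeta^1)^*\bar x_1+(\zeta^1)^*\zeta^2 .$$
The real and imaginary parts of each term have posterior second moment at most $|S|$. Hence
$$\mathbb E\big\langle\big|R_1^{1,2}-|\bar x_1|^2\big|\big\rangle\le C(\partial_hq/d)^{1/4}. \tag{15}$$

*Fluctuations of $|\bar x_1|^2$.* Put $\delta=d^{-1/3}$ and $\tau_0=2d\delta$. Observe in addition $\eta_\tau=\tau x_1^0+\mathcal B_\tau$ for $0\le\tau\le\tau_0$, where $\mathcal B$ is an independent Brownian motion in $\mathbb R^{2d}$. Let $\mu_\tau$ be the posterior mean of $x_1^0$ at time $\tau$. It is a martingale with $\mu_0=\bar x_1$.

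Observing all $r$ factors in this way up to time $\tau_0$ is equivalent to replacing $h$ by $h+\delta$. Therefore
$$\mathbb E|\mu_\tau-\mu_0|^2=\mathbb E|\mu_\tau|^2-q(t,h)\le q(t,h+\delta)-q(t,h). \tag{16}$$

Let $\widetilde{\mathcal B}_\tau=\eta_\tau-\int_0^\tau\mu_{\tau'}\,d\tau'$ be the innovation Brownian motion. Itô's formula gives
$$\log\big\langle e^{\eta_{\tau_0}\cdot x_1-\tau_0/2}\big\rangle=\int_0^{\tau_0}\mu_\tau\cdot d\widetilde{\mathcal B}_\tau+\frac12\int_0^{\tau_0}|\mu_\tau|^2d\tau .$$
Given $x^0$, the left side is a $C\sqrt d$-Lipschitz function of the standard Gaussian vector $(Z,g,\mathcal B_{\tau_0}/\sqrt{\tau_0})$. By unitary invariance, its conditional law does not depend on $x^0$. So its variance is at most $Cd$. The stochastic integral has variance at most $\tau_0$.

It follows that $\tau_0^{-1}\int_0^{\tau_0}|\mu_\tau|^2d\tau$ has standard deviation at most $C/(\delta\sqrt d)$. Comparing this average with $|\mu_0|^2$ by (16), we get
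$$\mathbb E\big||\bar x_1|^2-q\big|\le4\big(q(t,h+\delta)-q(t,h)\big)^{1/2}+\frac C{\delta\sqrt d}. \tag{17}$$

Since $q$ is monotone in $h$ with values in $[0,1]$,
$$\int_0^{h_0}\partial_hq\,dh\le1,\qquad\int_0^{h_0}\big(q(t,h+\delta)-q(t,h)\big)dh\le\delta .$$
Integrating (15) and (17) and using Jensen's inequality gives $\int_0^{h_0}\Delta\,dh\le Cd^{-1/6}$. ∎

Formulas of the following type are well known in tensor estimation; see [CMX]. We give a proof by the adaptive interpolation method of [BM].

**Lemma 7.** For all $t,h\ge0$,
$$\varphi(t,h)\to\Phi(t,h):=\frac12\max_{0\le a<1}\{ta^p+ha+a+\log(1-a)\}.$$

*Proof.* At $t=0$ the factors decouple, and $|y_j|^2/(2d)\to1+h$ in $L^1$. Laplace's method gives
$$\varphi(0,h)\to\max_{|u|<1}\Big\{u\sqrt{h(1+h)}+\tfrac12\log(1-u^2)\Big\}-\frac h2=\frac{h-\log(1+h)}2=\Phi(0,h).$$
By the Lipschitz bound, this convergence is locally uniform.

Now fix $t>0$. For a continuous function $b:[0,t]\to[0,1]$, put
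$$h_\tau=h+\int_0^\tau p\,b_{\tau'}^{p-1}d\tau',\qquad q_\tau=q(t-\tau,h_\tau).$$
Differentiate $\varphi(t-\tau,h_\tau)$ in $\tau$ and use (14). This gives
$$\varphi(t,h)=\Phi(0,h_t)+\frac12\int_0^t\big(q_\tau^p-p\,b_\tau^{p-1}q_\tau\big)d\tau+\mathcal E, \tag{18}$$
where
$$|\mathcal E|\le o(1)+C\int_0^t\Delta(t-\tau,h_\tau)\,d\tau .$$
We use twice the convexity inequality $u^p\ge pv^{p-1}u-(p-1)v^p$, valid for $u,v\ge0$.

*Lower bound.* Take $b_\tau\equiv a$, where $a\in[0,1)$ is fixed. The integrand in (18) is at least $-(p-1)a^p$. Also,
$$2\Phi(0,h_t)\ge(h+tpa^{p-1})a+a+\log(1-a).$$
Hence
$$\varphi(t,h)\ge\tfrac12\{ta^p+ha+a+\log(1-a)\}-|\mathcal E|.$$

*Upper bound.* Solve $\dot h_\tau=p\,q(t-\tau,h_\tau)^{p-1}$ starting from $h$, and take $b_\tau=q_\tau$. The solution exists and is unique, because for fixed $d$ the function $q$ is continuous and is Lipschitz in $h$. Let $a$ attain the maximum in $\Phi(0,h_t)$. Then (18) becomes
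$$\varphi(t,h)=\frac12\Big\{ha+a+\log(1-a)+\int_0^t\big(paq_\tau^{p-1}-(p-1)q_\tau^p\big)d\tau\Big\}+\mathcal E\le\Phi(t,h)+|\mathcal E| .$$

*The error.* In both cases the map $h\mapsto h_\tau$ is increasing and does not decrease distances. In the second case this holds because $q$ is nondecreasing in $h$. Moreover $h_\tau\le h+pt$. By Lemma 6, the integral of $|\mathcal E|$ over any bounded interval of starting points $h$ tends to $0$. Average the two bounds over a short interval and use the Lipschitz continuity in $h$. The lemma follows. ∎

### 5.2 A product vector of high energy

From now on $t=t_*$. The relative entropy of the law of $Y$ with respect to that of $Z$ is $N\varphi(t_*,0)$. By (4) and Lemma 7, this is $o(N)$.

For $\lambda>0$, the entropy inequality and Gaussian concentration give
$$\lambda\,\mathbb EM(Y)\le N\varphi(t_*,0)+\log\mathbb Ee^{\lambda M(Z)}\le o(N)+\lambda w+\lambda^2/2 .$$
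Optimizing in $\lambda$,
$$\mathbb EM(Y)\le w+o(\sqrt d). \tag{19}$$

Let $v=\bar x_1\otimes\cdots\otimes\bar x_r$. Then $|v|\le1$ and $\mathbb E|v|^2=q^r+O(\Delta)$. Since $v$ is a product vector, $v^*Yv\le|v|^2M(Y)$. Also $\operatorname{Var}M(Y)\le1$, because the conditional law of $M(Y)$ given $x^0$ does not depend on $x^0$. Hence
$$\mathbb E\,v^*Yv\le\mathbb E|v|^2\ \mathbb EM(Y)+1. \tag{20}$$

To compute the left side, let $O$ be the Hermitian part of $\bigotimes_jx_j^{2j-1}(x_j^{2j})^*$. Then $vv^*=\langle O\rangle$. Gaussian integration by parts in $Z$ gives
$$\mathbb E\,v^*Yv=\sqrt{Nt_*}\ \mathbb E\Big\langle O\cdot\Big(P(x^0)+\sum_{l=1}^pP(x^l)-pP(x^{p+1})\Big)\Big\rangle .$$
We have
$$O\cdot P(x^l)=\operatorname{Re}\prod_{j=1}^rR_j^{l,2j-1}R_j^{2j,l}.$$
For $1\le l\le p$, exactly one of the $p$ factors has two equal sample indices, and that factor equals $1$. The expectation is then $q^{p-1}+O(\Delta)$. For $l=0$ and $l=p+1$ it is $q^p+O(\Delta)$, by exchangeability. Thus
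$$\mathbb E\,v^*Yv=\sqrt{Nt_*}\,\big(pq^{p-1}-(p-1)q^p+O(\Delta)\big). \tag{21}$$

Choose a subsequence of dimensions along which $w/\sqrt d$ tends to its lower limit. By Lemma 6, along a further subsequence $\Delta(t_*,h)\to0$ for almost every $h\in(0,1)$.

By convexity and Lemma 7, $q(t_*,h)\to2\partial_h\Phi(t_*,h)$ wherever this derivative exists, and so for almost every $h$. The limit is a maximizer $a(h)$ of $f(a)+ha$. We have $f(a(h))+ha(h)\ge ha_*$. By (4), this forces $a(h)\ge a_*$ and $f(a(h))\ge-h$. Hence $a(h)\to a_*$ as $h\downarrow0$.

For almost every $h\in(0,1)$, (19)–(21) now give
$$\liminf\frac w{\sqrt d}\ge\sqrt{pt_*}\ a(h)^{r-1}\big(p-(p-1)a(h)\big).$$
Let $h\downarrow0$. By (5), $\sqrt{pt_*}\,a_*^{r-1}=(1-a_*)^{-1/2}$, so the right side tends to $\gamma_r$. This completes the proof of Theorem 3. ∎

## 6. Proofs of Theorem 1 and Corollary 4

*Proof of Theorem 1.* By passing to subsequences, we may assume that either $s/D\to\infty$ or $s=O(D)$.

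**Case $s/D\to\infty$.** Let $\|\cdot\|$ be the gauge of a convex body in $V$. Suppose that $\|B\|\le\Lambda|B|$ for all $B$, where $\Lambda=o(\mathbb E\|G\|)$. Consider
$$\chi=\|W-(\operatorname{tr}W)I/D\|=\operatorname{tr}W\cdot\|\rho-I/D\| .$$
Since $\operatorname{tr}W$ and $\rho$ are independent, (F2) gives $\mathbb E\chi\sim\sqrt s\,\mathbb E\|G\|$. The Poincaré inequality gives
$$\operatorname{Var}\chi\le C\Lambda^2\,\mathbb E\|A\|_{op}^2\le C\Lambda^2s.$$
Also $\operatorname{tr}W/(Ds)\to1$ in probability. Therefore
$$\frac{D\sqrt s\,\|\rho-I/D\|}{\mathbb E\|G\|}\to1\quad\text{in probability}.$$

Apply this to $\|\cdot\|_K$ with $\Lambda=CD$, and to $M$ and $|\cdot|$ with $\Lambda=1$. Theorems 2 and 3 show that the condition on $\Lambda$ holds. They also give, in probability,
$$\|\rho-I/D\|_K\sim\sqrt{\frac{s_*}s},\qquad M(\rho)-\frac1D\sim\frac1{\sqrt{ss_*}},\qquad\operatorname{tr}\rho^2-\frac1D\sim\frac1s .$$
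The first relation proves part 1. The other two prove part 2.

**Case $s=O(D)$.** Only part 2 is relevant. The Wishart moment formula gives $\mathbb E\operatorname{tr}W^2=Ds(D+s)$ and $\mathbb E\operatorname{tr}W^3\le CDs(D+s)^2$. By the Poincaré inequality, $\operatorname{Var}\operatorname{tr}W^2\le C\,\mathbb E\operatorname{tr}W^3$. Hence, in probability,
$$\operatorname{tr}W^2/\operatorname{tr}W=D+s+o(D).$$
For a fixed unit vector $v$, the function $|A^*v|$ is $1$-Lipschitz in $A$ and has mean at most $\sqrt s$. A union bound over the net shows that, with probability tending to $1$,
$$M(W)\le\big(\sqrt s+C\sqrt{d\log d}\big)^2=s+o(D).$$
So $\operatorname{tr}W^2/\operatorname{tr}W>M(W)$, which is the inequality $\operatorname{tr}\rho^2>M(\rho)$. ∎

*Proof of Corollary 4.* We have
$$\frac{\mathbb E|G|}{\mathbb E\|G\|_K}\le\operatorname{vrad}(K)\le\frac w{\mathbb E|G|}.$$
The left inequality follows from polar coordinates and Jensen's inequality. The right one is Urysohn's inequality. By Theorems 2 and 3, both sides are asymptotic to $\gamma_r\sqrt d/D$.

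The second assertion follows from $\operatorname{vrad}(\mathcal D)\sim e^{-1/4}D^{-1/2}$. This is a consequence of Stirling's formula and the exact volume [ZS]
$$\operatorname{vol}\mathcal D=\sqrt D\,(2\pi)^{D(D-1)/2}\,\frac{\prod_{k=1}^{D-1}k!}{(D^2-1)!}. \qquad ∎$$
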